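# The longest common subsequence of two random words has linear variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the length of the longest common subsequence of two independent i.i.d. words of length $n$ has variance of order $n$, for every nondegenerate letter distribution on a finite alphabet. This includes uniform binary words and confirms Waterman's conjecture. Amsalu, Houdré and Matzinger obtained this order for uniform words after inserting long constant blocks, assuming differentiability of the mean LCS curve. We need neither the blocks nor the assumption.

## 1. Results

Let $\mu,\nu$ be laws of full support on a finite alphabet $\mathcal A$ with at least two letters. Let $X_n$ and $Y_m$ be independent words of lengths $n$ and $m$, with i.i.d. letters of laws $\mu$ and $\nu$. Write $L(x,y)$ for the length of a longest common subsequence.

**Previous results.** Steele [13] proved $\operatorname{Var}L(X_n,Y_n)\le n$. Chvátal and Sankoff [6] conjectured a sublinear variance, and Waterman [14] a linear one. Linear lower bounds are known:

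- when one letter has probability close to 1 (Lember–Matzinger [12], Houdré–Ma [10]);
- in models where one word contains a letter absent from the other (Bonetto–Matzinger [4], Houdré–Liu [9]);
- when sparse long blocks are added to a uniform word, provided the mean LCS curve is differentiable at its maxima (Amsalu–Houdré–Matzinger [2]).

See also [7]. For uniform words it was not known that the variance tends to infinity [5, §1].

Put
$$q_-=\Big(\sum_c\frac{\nu(c)}{\mu(c)}\Big)^{-1}<1<q_+=\sum_c\frac{\mu(c)}{\nu(c)}.$$
Outside $(q_-,q_+)$, one of $X_n$ and $Y_{\lfloor qn\rfloor}$ is typically a subsequence of the other up to $o(n)$ letters.

**Theorem 1.** For every $q\in(q_-,q_+)$,
$$\operatorname{Var}L(X_n,Y_{\lfloor qn\rfloor})=\Theta(n).$$

For $\mu=\nu$ and $q=1$, Houdré and Işlak [8, Theorem 1.1] prove asymptotic normality assuming $\operatorname{Var}L(X_n,Y_n)\ge cn$. Theorem 1 verifies that assumption.

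The main step is that some deterministic word is more similar to a random word than another random word is. With lengths rounded down, define
$$g(s,t)=\lim_n\frac{\mathbb E L(X_{sn},Y_{tn})}n,\qquad \psi_X(s,t)=\lim_n\max_{|x|=sn}\frac{\mathbb E L(x,Y_{tn})}n.$$
Define $\psi_Y$ symmetrically, and put $\varphi(q)=g(1,q)$. By superadditivity, $g,\psi_X,\psi_Y$ exist and are concave and homogeneous.

**Theorem 2.** For every $q\in(q_-,q_+)$, we have $\psi_X(1,q)>\varphi(q)$ or $\psi_Y(1,q)>\varphi(q)$.

In particular, for $\mu=\nu$ some periodic word beats the Chvátal–Sankoff constant. Bukh and Cox [5] observed this numerically.

We also remove the differentiability assumption in the model of [2]. There $\mu=\nu$ is uniform and $X$ is cut into tiles of length $2d$. Independently in each tile, with probability $p$, the central $\ell$ letters are replaced by a constant block. Theorem 1 covers $p=0$.

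**Theorem 3.** Let $0<p<1$, and let $\ell=\ell(d)$ satisfy $\sqrt{d\log d}\ll\ell\ll d$. For every sufficiently large fixed $d$, the variance in this model is $\Theta(n)$.

**Outline.** Section 4 deduces Theorem 1 from Theorem 2. To prove Theorem 2, suppose it fails. The constant blocks occurring naturally in $X$ then force many nearly optimal alignments (Section 5). These force an exponential moment bound, which we call rigidity (Section 6). Rigidity cannot hold for both words (Section 7). The proof gives no explicit constant in Theorem 1.

Constant blocks are used in this problem in [2, 3], random insertion in [4], and counting of partitions in [2, 11]. Section 6 uses Shannon's covering argument and the blowing-up idea of Ahlswede, Gács and Körner.

## 2. Preliminaries

Fix $q\in(q_-,q_+)$. Constants $c,C$ may change from line to line, and "whp" means with probability tending to 1. A *factor* is a contiguous subword, and $y(j,j']=y_{j+1}\cdots y_{j'}$.

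$L(x,y)$ is the maximal score of a path from $(0,0)$ to $(|x|,|y|)$ with steps $(1,0),(0,1),(1,1)$, where a diagonal step scores 1 if its two letters agree. We call the coordinates *row* and *column*. A fixed rule selects an optimal path, the *geodesic*. A *slab* is a factor $X(i,i+u]$. A path assigns to it the *piece* $Y(j,j']$, where $j,j'$ are the columns at which the path first reaches rows $i,i+u$.

"Concentration" means McDiarmid's inequality: a function of $s$ independent variables, each affecting it by at most 1, deviates from its mean by $t$ with probability at most $2e^{-2t^2/s}$. If events $E_i$ of probability at least $p$ depend on disjoint sets of independent variables, orthogonality gives
$$\operatorname{Var}Z\ge p\sum_i\big(\mathbb E[Z\mid E_i]-\mathbb EZ\big)^2.\tag{1}$$

Let $f(n,m)=\mathbb EL(X_n,Y_m)$. We need a version of Alexander's bound [1].

**Lemma 1.** The function $f$ is concave in each variable, and $g-C\sqrt{s\log s}\le f\le g$, where $s=n+m+2$.

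*Proof.* A path from $(0,0)$ to $(n,m+2)$ meets any path from $(0,1)$ to $(n,m+1)$. Exchanging tails gives $f(n,m+2)+f(n,m)\le2f(n,m+1)$. Splitting $X_{2n}$ in the middle and using concentration,
$$f(2n,2m)\le\max_j[f(n,j)+f(n,2m-j)]+C\sqrt{s\log s}\le 2f(n,m)+C\sqrt{s\log s}.$$
Iterate. The bound $f\le g$ is superadditivity. ∎

A *supporting line at $q$* is a pair $(a,b)$ with $g(s,t)\le as+bt$ everywhere and equality at $(1,q)$. Its *contact set* is $\{p:\varphi(p)=a+bp\}$. Given such a line, put
$$S(x,y)=L(x,y)-a|x|-b|y|.$$

**Lemma 2.** Every supporting line at $q$ satisfies
$$a,b>0,\qquad a+b<1,\qquad a+bq_+>1,\qquad a/q_-+b>1.$$
Its contact set is a compact subinterval of $(q_-,q_+)$.

*Proof.* Greedy embedding of $X_n$ uses $(q_++o(1))n$ letters of $Y$, so $\varphi(p)=1$ for $p\ge q_+$. After deleting $\lfloor\epsilon n\rfloor$ specified letters, $X_n$ embeds in $Y_{qn}$ with probability at most $e^{-cn}$, uniformly for small $\epsilon$. A union bound gives $\varphi(q)<1$. Symmetrically, $\varphi(q)<q$ and $\varphi(p)=p$ for $p\le q_-$. These facts give $a,b>0$ and $a+b<1$.

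Fix $k$ with $a(k+1)>1$. Given $y$ of length $k+1$, the *greedy rule* reads $X$ until $y$ is embedded. The *improved rule* differs in one case: if $y=cc'^k$ with distinct letters $c,c'$, and $X$ begins with $c'^k$, it stops after $k$ letters. In that case the greedy rule reads at least $2k+1$ letters, so stopping early increases $S$ by at least $a(k+1)-1>0$.

Apply the improved rule to successive blocks of $Y$. By the law of large numbers and the supporting inequality, its mean value of $S$ is at most 0. The greedy mean, $(k+1)(1-b-a/q_-)$, is therefore negative. Symmetry gives $a+bq_+>1$. So the contact set contains neither $q_-$ nor $q_+$. ∎

Let $F=[q_1,q_2]$ be the set of $p$ such that $\varphi$ is affine between $p$ and $q$. It is the union of the contact sets of the supporting lines at $q$. Let $[a_-,a_+]$ be the range of their coefficients $a$. The line with $a=a_-$ touches $\varphi$ on $[q_1,q]$, and the line with $a=a_+$ touches it on $[q,q_2]$. Call $q$ *extreme* if it is not interior to an interval on which $\varphi$ is affine.

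Fix a compact neighbourhood $F'\subset(q_-,q_+)$ of $F$. Let $0$ be a letter of least $\nu$-probability, so that $1/\nu(0)\ge q_+$. By Lemma 2 and compactness, there is $\delta\in(0,1/4)$ such that every supporting line at a point of $F'$ satisfies
$$\min(\ell,\nu(0)m)\le a\ell+bm-4\delta\ell\qquad(\ell,m\ge0).\tag{2}$$
Indeed, it suffices to check $m=0$ and $m=\ell/\nu(0)$.

Let $R$ be an infinite i.i.d. word of law $\mu$, with prefixes $R_u$. A word *$v$ is $u$-typical* if
$$|L(w,v')-g(|w|,|v'|)|\le u^{2/3}$$
for all factors $w$ of $R_{2u}$ and all factors $v'$ starting in the first $u^2$ positions of $v$. Only $|v'|\le\lceil2q_+u\rceil$ needs checking, by monotonicity. Lemma 1 and concentration give, for large $u$ and every $m$,
$$\mathbb P(Y_m\text{ is not $u$-typical})\le e^{-u^{1/4}}.\tag{3}$$

**Lemma 3.** Let $\xi_1,\dots,\xi_T,Y$ be independent. Declare some pairs $(\xi_s,v)$ bad, so that $(\xi_s,Y_m)$ is bad with probability at most $p$ for all $s,m$. Consider all sequences of $T$ consecutive factors $v_s$ of $Y$, with a given starting position and total length $O(Tu)$. The probability that some such sequence has at least $\rho T$ bad pairs is at most $(Cu)^Tp^{\rho T}$.

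*Proof.* There are at most $(Cu)^T$ choices of lengths and of bad indices. For each choice the pairs are independent. ∎

## 3. Inserting and overwriting letters

An *ensemble* is the following law of an independent pair $(X,Y)$. The word $Y$ is i.i.d. of length $qn+O(1)$. For $X$, start with an i.i.d. word whose length $N$ is uniform in $[n,n+\Delta]$. Then, $M$ times, overwrite a uniformly chosen interval by an independent copy of some random word of fixed length at most $\log^2n$.

An ensemble is *standard* if $\Delta=n^{0.4}$ and $M\le n^{0.6}$. It is *plain* if $M=0$ and $\Delta\in\{n^{0.4},\sqrt n\}$. In both cases
$$\mathbb ES(X,Y)\ge-n^{0.7}\tag{4}$$
for large $n$. Our asymptotic statements hold along every sequence of ensembles, and hence uniformly.

Split $X=X^-X^+$ at a uniform row $i$. With $R$ independent, put
$$G(u)=L(X^-R_uX^+,Y).$$
The insertion shifts $N$ by $u$ and excludes $O(u+\log^2n)$ positions for each overwritten interval. So $(X^-R_uX^+,i)$ has the law of $(X,i)$ up to total variation $O((u+\log^2n)/\Delta)$. The error is $O(u/\Delta)$ if $M=0$. The same holds for $(X^-R_uX^+,i+u)$. We may thus regard $R_u$ as a uniformly placed slab of $X$, and $G(u+r)-G(u)$ has nearly the law of $G(r)-G(0)$.

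A *cut* is a pair $(j,m)$, with piece $v=Y(j,j+m]$ and outer score
$$B(j,m)=L(X^-,Y(0,j])+L(X^+,Y(j+m,|Y|]).$$
Then $G(u)=\max_{j,m}[B(j,m)+L(R_u,v)]$. The geodesic determines the *optimal cut at $u$*. We will use the following property.

> **(I)** If $r\to\infty$ and $r=O(n^{0.1})$, then the distance of $(G(r)-G(0))/r$ from $[a_-,a_+]$ tends to 0 in probability.

**Lemma 4.** Let $u\to\infty$ with $u\le n^{0.2}$, and let $(j,m)$ be the optimal cut at $u$.

(a) Its piece is $u$-typical whp. It also avoids, whp, any other bad event satisfying the bound (3) and determined by the piece, $R$ and independent auxiliary randomness. In a plain ensemble the failure probability is at most $C(u^{-1/5}+u/\Delta)$, for all $u=O(\sqrt n)$.

(b) We have $\operatorname{dist}(m/u,F)\to0$ in probability.

(c) If $q$ is extreme, then $m/u\to q$ in probability and (I) holds.

*Proof.* Cut $X$ into slabs of length $u$ with a uniform offset, and give each slab its own auxiliary randomness. A fraction $o(1)$ meet overwritten letters. By Lemma 3, at most a fraction $u^{-1/5}$ of the others are bad, except with probability $e^{-cn/u}$. This gives (a).

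Fix a supporting line and let $d(p)=a+bp-\varphi(p)\ge0$. A slab and its piece have $S\le-u\,d(m/u)+u^{2/3}$ if typical, and $S\le-u\,d(m/u)+u$ always. The two end pieces have $S\le u-bm$. Summing and using (4), we find that the average of $d(m/u)$ over slabs has mean $o(1)$, and that the end pieces have mean length $o(n)$. So the mean of $m/u$ over slabs tends to $q$. Since $d$ grows linearly at infinity, its mean distance from the contact set tends to 0. This gives (b).

If $q$ is extreme, it is an endpoint of the contact set, so $m/u\to q$. Take $u=Pr$ with $P$ fixed. Using the optimal cuts at $u$ and at $u'=u+r$, we get whp
$$g(u',qu)-g(u,qu)-o(r)\le G(u')-G(u)\le g(u',qu')-g(u,qu')+o(r).$$
Divide by $r$ and let $P\to\infty$ to obtain (I). ∎

The *deficit* of a path is $L(X,Y)$ minus its score. The deficit of a point is the least deficit of a path through it. Let $\mathcal N_t(i)$ count the points of row $i$ with deficit at most $t$.

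**Lemma 5.** Let $q$ be extreme, $u\to\infty$ and $u=O(n^{0.1})$.

(a) For each $\zeta>0$ there is $\epsilon>0$ with the following property. Whp, $\operatorname{dist}(m/u,F)\le\zeta$ for every cut satisfying
$$B(j,m)+g(u,m)\ge G(u)-\epsilon u,\qquad L(R_{u'},v)\ge g(u',m)-\epsilon u\quad(u'\le2u).$$

(b) If $u/\log n\to\infty$, then whp every path of deficit $O(\log n)$ crosses the slab with $\operatorname{dist}(m/u,F)=o(1)$ and scores at least $g(u,m)-o(u)$ there.

*Proof.* Put $p=m/u$ and apply (I) between $u$ and $(1\pm\kappa)u$. Every cut as in (a) satisfies
$$g(1+\kappa,p)-g(1,p)\le a_+\kappa+3\epsilon,\qquad g(1,p)-g(1-\kappa,p)\ge a_-\kappa-3\epsilon.$$
Supporting lines at points above $q_2+\zeta/2$ have $a\ge a_++c$. Those below $q_1-\zeta/2$ have $a\le a_--c$. Choosing first $\kappa$ and then $\epsilon$ small proves (a).

In (b), concentration gives $L(R_{u'},v)=g(u',|v|)+o(u)$ simultaneously for all $u'\le 2u$ and all factors $v$ of $Y$. Apply (a). ∎

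The next lemma turns a local gain into a global one, even if $\varphi$ has corners. Let $W$ be an independent random word of length $h$, where $h\to\infty$ and $h\le\log^2n$. Let $D$ be the change in $L(X,Y)$ when $W$ overwrites a uniformly chosen interval. A cut *wins at $u$ with margin $\sigma$* if its piece is $u$-typical, $\operatorname{dist}(m/u,F)=o(1)$, and
$$B(j,m)+g(u,m)+L\big(W,Y(j,j+\lfloor qh\rfloor]\big)-\varphi(q)h\ge G(u)+\sigma h.\tag{5}$$

**Lemma 6.** Assume (I), and fix $\sigma>0$ and $\eta\ge0$. Suppose that for every large fixed integer $P$, some cut wins at $Ph$ with margin $\sigma$, with probability at least $1-\eta-o(1)$. Then
$$\mathbb P(D\ge\sigma h/2)\ge1-\eta-o(1).$$

*Proof.* Let $D(u)$ be the change in $G(u)$ when $W$ replaces the first $h$ letters of $R_u$. It has asymptotically the law of $D$. Fix $k$, take $P$ large in terms of $k$, and consider the grid $u_s=(P+s\lceil q/q_1\rceil)h$ for $1\le s\le k$.

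For a cut winning at a grid value $u$, let $\tilde m=m+o(h)$ be the nearest point of $uF$, and put $z=\tilde m-qu$. Call the cut *usable* if
$$(u-h)(q_1-q)\le z\le(u-h)(q_2-q).$$
In that case $(\tilde m-qh)/(u-h)\in F$, so
$$g(u,\tilde m)=\varphi(q)h+g(u-h,\tilde m-qh).$$
Align $W$ with the first $\lfloor qh\rfloor$ letters of the piece, and $R(h,u]$ with the rest. Typicality and (5) give $D(u)\ge\sigma h-o(h)$.

Suppose $z$ is too large, which forces $q_2>q$. At any larger grid value $u'$,
$$0\le \tilde m-qu'\le u(q_2-q)\le(u'-h)(q_2-q).$$
So the cut is usable at $u'$. By (I), whp,
$$g(u',\tilde m)-g(u,\tilde m)=a_+(u'-u)\ge G(u')-G(u)-o(h).$$
Thus (5) persists at $u'$ up to $o(h)$, and $D(u')\ge\sigma h-o(h)$.

If $z$ is too small, the same argument with $a_-$ works at every smaller grid value. Usability then follows from $q_1(u-u')\ge(q-q_1)h$.

So at most two grid values have a winning cut but $D(u)<\sigma h/2$: the first with a winning cut whose $z$ is too large, and the last with one whose $z$ is too small. Averaging over the grid gives the bound $1-\eta-2/k-o(1)$. Let $k\to\infty$. ∎

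## 4. Theorem 2 implies Theorem 1

The upper bound is the Efron–Stein inequality. For the lower bound, assume by symmetry that $\psi_X(1,q)>\varphi(q)+2\sigma$ with $\sigma>0$. Suppose that $\operatorname{Var}L(X_n,Y)=o(n)$ along a subsequence. We first find a plain ensemble satisfying (I) and
$$\max_{n\le N\le n+\Delta}\operatorname{Var}L(X_N,Y)=o(n).\tag{6}$$
If $q$ is extreme, take $\Delta=n^{0.4}$ and use Lemma 4.

**The non-extreme case.** Take $\Delta=\sqrt n$. The supporting line $(a,b)$ is now unique, and $q_1<q<q_2$. By Lemma 1, the unit increments of $f$ are $a+o(1)$ and $b+o(1)$ within distance $O(\sqrt n)$ of $(n,qn)$.

Append $r',m'=O(\sqrt n)$ letters to the two words, with $m'/r'\in F$. The increase in $L$, minus the LCS length of the appended words, is nonnegative, is $O(\sqrt n)$, and has mean $o(\sqrt n)$. Hence the increase is $ar'+bm'+o(\sqrt n)$ in $L^2$. Every displacement $(r,0)$ with $r=O(\sqrt n)$ is a difference of two such displacements. Therefore
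$$\|L(X_{n+r},Y)-f(n,|Y|)-ar\|_2=o(\sqrt n)\qquad(0\le r\le3\sqrt n).\tag{7}$$
This gives (6).

Put $\chi(r)=r^{-1}\mathbb E|G(r)-G(0)-ar|$. We claim that for large $r\le\sqrt n$,
$$\chi(r)\le\chi(2r)+C\omega^{1/3},\qquad \omega=r^{-1/5}+r/\sqrt n.\tag{8}$$
Let $T=\lceil\omega^{-1/3}\rceil$ and $u_s=(C_0T+s)r$ for $0\le s\le2T$. Choose the integer $C_0$ so that $u_{2T}/u_0<\min(2,q_2/q_1)$.

The concave function $u\mapsto g(u,m)-au$ is maximal on $[m/q_2,m/q_1]$, so it is monotone on $[u_0,u_{2T}]$. Let $z_s$ be the maximum of $B(j,m)+g(u_s,m)-au_s$ over cuts that are $u_{s'}$-typical for some $s'$. As a maximum of monotone sequences, $(z_s)$ is first nonincreasing and then nondecreasing. Its increments have size at most $r$. Hence
$$\sum_{s<2T}|z_{s+1}-z_s|\le\sum_{s<T}|z_{2s+2}-z_{2s}|+2r.$$
By Lemma 4(a), $z_s=G(u_s)-au_s+O((Tr)^{2/3})$ for all $s$, except with probability $CT^2\omega$. Divide by $2Tr$ and take expectations. This gives $\chi(r)\le\chi(2r)+1/T+CT^2\omega$, which is (8).

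Iterate (8) until the argument lies in $[\epsilon\sqrt n,2\epsilon\sqrt n]$, where $\chi=o(1)$ by (7). The errors sum to at most $C(r^{-1/15}+\epsilon^{1/3})$. Since $\epsilon$ is arbitrary, (I) follows.

**Conclusion.** Let $h\to\infty$ so slowly that the maximum in (6) is $o(n\mu_{\min}^h/h)$. Choose a deterministic word $W$ of length $h$ with $\mathbb EL(W,Y_{qh})\ge(\varphi(q)+2\sigma)h$.

By concentration and Lemma 4(a),(b), the optimal cut at $Ph$ wins with margin $\sigma$ whp, for each large fixed $P$. Lemma 6 and $|D|\le h$ give $\mathbb ED\ge1$. So for some $N$ there are at least $n/(2h)$ disjoint intervals over which
$$\mathbb E[L\mid X(i,i+h]=W]-\mathbb EL$$
averages at least 1. By (1), $\operatorname{Var}L(X_N,Y)\ge n\mu_{\min}^h/(2h)$, a contradiction. ∎

## 5. Constant blocks force many nearly optimal paths

It suffices to prove Theorem 2 for extreme $q$. Indeed, any other $q$ is interior to a maximal interval on which $\varphi$ is affine, and its endpoints are extreme points in $(q_-,q_+)$. On that interval $\psi_X(1,\cdot)-\varphi$ and $\psi_Y(1,\cdot)-\varphi$ are concave and nonnegative. Positivity at an endpoint therefore gives positivity in the interior.

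In Sections 5–7, $q$ is extreme, ensembles are standard, and $|Y|=\lfloor qn\rfloor$. Let $(H_X)$ be the hypothesis $\psi_X(1,q)=\varphi(q)$, and define $(H_Y)$ similarly. Under $(H_X)$, a supporting line of $\psi_X$ at $(1,q)$ also supports $g$, and
$$\mathbb ES(x,Y_m)\le0\quad\text{for all words $x$ and all $m$.}\tag{9}$$

**The planting experiment.** Let $\ell=\lfloor c_0\log n\rfloor$ with $0<c_0\le1/2$, and let $u=P\ell$. Here $P$ is a large fixed integer, independent of $c_0$. Replace the slab $R_u$ by $R^\circ=0^\ell R(\ell,u]$. Let $(j,m)$ be the cut of the new geodesic, with piece $v$. Call the block *improvable* if
$$L(R_u,v)\ge L(R^\circ,v)+\delta\ell.$$

Extend $Y$ by i.i.d. letters if necessary. A column $j$ is *regular* if every factor $v'$ of $Y(j,j+\lceil2q_+u\rceil]$ has at most $\nu(0)|v'|+\delta\ell$ zeros and satisfies
$$|L(w,v')-g(|w|,|v'|)|\le\delta\ell$$
for all factors $w$ of $R_{2u}$. A fixed column is irregular with probability at most $e^{-2c_1\ell}$, for some $c_1>0$. So whp $R$ is *good*, meaning that this probability given $R$ is at most $e^{-c_1\ell}$.

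**Lemma 7.** There is a constant $K_1$ such that, whp in the planting experiment:

(a) if $j$ is regular, the block is improvable;

(b) if $j$ is irregular, then $\mathcal N_{K_1\ell}(i)\ge e^{c_1\ell/2}$ in the unplanted word.

*Proof.* The new geodesic has deficit at most $2\ell$ in the unplanted word. If $j$ is regular, Lemma 5(a) gives $m/u\in F'$, provided $P$ is large. Apply (2) with a supporting line at $m/u$:
$$L(R^\circ,v)\le\max_{m'}\big[\min(\ell,\nu(0)m')+g(u-\ell,m-m')\big]+2\delta\ell\le g(u,m)-2\delta\ell.$$
Also $L(R_u,v)\ge g(u,m)-\delta\ell$. This proves (a).

For (b), condition on $X^\pm$ and a good $R$. Resampling the window that determines the regularity of a column changes every deficit by at most $t=2\lceil2q_+u\rceil$. Put $J=e^{c_1\ell/2}$.

Suppose that $j$ is irregular, that $(i,j)$ has deficit at most $2\ell$, and that $\mathcal N_{2\ell+2t}(i)<J$. After resampling the window of $j$, this point has deficit at most $2\ell+t$, and $\mathcal N_{2\ell+t}(i)<J$. The resampled word has the law of $Y$ and is independent of the original window. Summing over $j$, the probability that such a $j$ exists is at most
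$$e^{-c_1\ell}\,\mathbb E\big[\mathcal N_{2\ell+t}(i);\ \mathcal N_{2\ell+t}(i)<J\big]\le e^{-c_1\ell/2}.\qquad∎$$

**Natural blocks.** A *cell* is a uniformly placed slab whose length $H$ is a multiple of $u$. Cut it into *slots* of length $u$. A slot is *marked* if it has no overwritten letter and begins with $0^\ell$. Attach to it the word $R_{2u}$ obtained by replacing those zeros with fresh i.i.d. letters and appending $u$ more.

Given that a uniformly chosen slot is marked, we see the planting experiment, up to $o(1)$ in total variation. So the expected number of marked slots with a given property is
$$\lambda\,\big(\mathbb P_{\rm planting}(\text{property})+o(1)\big),\qquad\lambda=\mu(0)^\ell H/u.\tag{10}$$

**Lemma 8.** Assume $(H_X)$. Let $H\sim n^\alpha$ with $0<\alpha\le0.1$, and take $c_0$ so small that $\mu(0)^\ell\ge H^{-1/4}$. Whp the cell has $(1+o(1))\lambda$ marked slots, and at least $\delta\lambda/2$ of them are not improvable.

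*Proof.* Whp the cell has no overwritten letter, and then the number of marked slots is binomial. This gives the first assertion.

By (9) and concentration, for any word $x$ of length at most $H$ independent of $Y$,
$$S(x,y)\le C\sqrt{H\log n}\quad\text{for all factors $y$ of $Y$,}\tag{11}$$
except with probability $n^{-4}$. (Factors longer than $H/b$ have $S<0$.) Sum along the geodesic over a partition into cells. By (4), (11) and Markov's inequality, a uniform cell and its piece have $S\ge-H^{0.6}$ whp.

Now replace the $\ell$ zeros in every marked slot by their fresh letters. The new word is independent of $Y$, so (11) applies to it. An improvable slot gains at least $\delta\ell$, and any other loses at most $\ell$. Thus
$$\delta\ell\,\#\{\text{improvable}\}-\ell\,\#\{\text{not improvable}\}\le2H^{0.6}=o(\lambda\ell).\qquad∎$$

Define
$$p(\theta,K)=\liminf_n\ \inf_{\text{standard ensembles}}\mathbb P\big(\mathcal N_{K\log n}(i)\ge n^\theta\big).$$

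**Lemma 9.** Under $(H_X)$, $\sup_{\theta,K>0}p(\theta,K)=1$.

*Proof.* Given $\theta,K$, apply Lemma 8 with $\alpha=\min(\theta/3,0.1)$. Put $t=(K+1)\log n$. By Lemma 5(b), whp every path of deficit at most $t$ uses at most $CH$ columns to cross the cell. So if the first row of the cell has $\mathcal N_t<n^{\theta/2}$, all its rows have $\mathcal N_t<n^\theta$.

By Lemma 8 and (10), with probability at least
$$\tfrac\delta2\,\mathbb P(\mathcal N_t(i)<n^{\theta/2})-o(1),$$
the planted block is not improvable and the planted word has $\mathcal N_t(i)<n^\theta$.

Planting changes deficits by at most $2\ell\le\log n$. On this event the unplanted word therefore has $\mathcal N_{K\log n}(i)<n^\theta$. By Lemma 7, up to an event of probability $o(1)$, it also has $\mathcal N_{K'\log n}(i)\ge n^{\theta'}$, for constants $K'\ge K+1$ and $0<\theta'\le\theta/2$. Hence
$$p(\theta',K')\ge p(\theta,K)+\tfrac\delta2\big(1-p(\theta',K')\big).$$
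Iterate. ∎

## 6. Many paths force rigidity

A *coupling* is a joint law of two words $(W_0,Z_0)$, where $W_0$ has a fixed length $n_0$ and $Z_0$ has the law of $Y_{\lfloor qn_0\rfloor}$. Its *gain* and *information* are
$$\sigma=\frac{\mathbb EL(W_0,Z_0)}{n_0}-\varphi(q),\qquad\iota=\frac{I(W_0;Z_0)}{n_0},$$
where $I$ is mutual information. Its *distortion* $\tau\le1$ is the least possible expected Hamming distance between $W_0$ and a copy of $X_{n_0}$, divided by $n_0$.

**Lemma 10.** Suppose $p(\theta,K)\ge1-\eta$ with $0\le\eta\le1/4$. If some coupling satisfies
$$\sigma>0,\qquad \iota\le\frac{\theta\sigma}{20K},\qquad\eta\tau\le\frac\sigma8,$$
then $(H_X)$ is false.

*Proof.* Keep the coupling fixed and let $n\to\infty$. Let $h$ be the least multiple of $n_0$ with $\sigma h\ge5K\log n$. Let $(W,Z)$ be the concatenation of $h/n_0$ independent copies of the coupling.

*Step 1: covering.* Call $(w,z)$ a *match* if
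$$L(w,z)\ge(\varphi(q)+0.9\sigma)h,\qquad\mathbb P(W=w\mid Z=z)\le n^{\theta/2}\,\mathbb P(W=w).$$
Since $\iota h\le(\theta/4+o(1))\log n$, Hoeffding's inequality shows that $(W,Z)$ is a match except with probability at most $\rho=e^{-c'h}$. Decrease $c'>0$ so that $\sqrt{c'n_0}\le\sigma/20$.

Say that a family of words *covers* if $W$ matches some member with probability at least $\rho$. Expose independent copies of $Z$ one at a time. While the set $\mathcal C$ of matched words has $W$-measure less than $\rho$, the event that $(W,Z)$ is not a match or $W\in\mathcal C$ has probability at most $2\rho$. By Markov's inequality, the next copy adds $W$-measure at least $n^{-\theta/2}/2$ to $\mathcal C$, except with probability $4\rho$. Hence, with $J=\lfloor n^{0.9\theta}\rfloor$,
$$\mathbb P(J\text{ independent copies do not cover})\le2^J(4\rho)^{J/2}\le n^{-cJ}.\tag{12}$$

For a fixed covering family, apply concentration to $\max_zL(W,z)$ as a function of the $h/n_0$ blocks of $W$. Its mean is at least $(\varphi(q)+0.9\sigma-\sqrt{c'n_0})h$. So, whp over $W$,
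$$\max_zL(W,z)\ge(\varphi(q)+0.8\sigma)h.\tag{13}$$

*Step 2: nearly optimal paths provide a covering family.* Fix a large $P$. Put $u=Ph$ and $T=\lfloor\log n\rfloor$. Take a cell of length $H=Tu$, divided into $T$ slabs. Append fresh letters to each slab to define typicality.

With probability at least $1-\eta-o(1)$, the first row has $n^\theta$ points of deficit at most $K\log n$. By Lemma 5(b), we can then select $2J$ paths of deficit at most $K\log n$ that cross the cell in disjoint intervals of columns, each of length $O(H)$.

By Lemma 3, with a union bound over starting columns, whp each path has typical pieces in all but $o(T)$ slabs. By Lemma 5(b), its score in the cell is at least $aH+bm-o(H)$ for one of the two extreme supporting lines at $q$. If its pieces have lengths $m_s$, it follows that
$$\sum_s\big[au+bm_s-g(u,m_s)\big]=o(H).$$
So all but $o(T)$ of its pieces are *admissible*, meaning typical with $\operatorname{dist}(m_s/u,F)=o(1)$. Consequently all but $o(T)$ slabs have at least $J$ admissible pieces. For large $P$ these pieces are longer than $|Z|$.

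We claim that their prefixes of length $|Z|$ cover in all but $o(T)$ slabs. Fix $\kappa>0$. Specify the starting columns, all piece lengths, a set of at least $\kappa T$ slabs, and $J$ pieces in each of those slabs. There are at most $(Cn)^{2J}(Cu)^{2JT}$ choices. For each choice the specified prefixes are disjoint factors of $Y$, hence independent. By (12), the probability that for some choice all the specified families fail to cover is at most
$$(Cn)^{2J}(Cu)^{2JT}n^{-c\kappa JT}.$$
This tends to 0, because $T\to\infty$ and $\log u=o(\log n)$. The claim follows.

*Step 3: overwriting gains on average.* Choose a uniform slab of the cell and an independent $W$. Admissible cuts satisfy
$$B(j,m)+g(u,m)\ge G(u)-0.2\sigma h-o(h).$$
By (13), one of them wins with margin $\sigma/2$, with probability at least $1-\eta-o(1)$. Lemma 6 gives $D\ge\sigma h/4$ with that probability.

We can also couple $W$ to an i.i.d. word $R'_h$ so that whp they differ in at most $\tau h+o(h)$ places. By Lemma 4(a), the optimal cut at $h$ is whp typical for both $R$ and $R'$. So $D\ge-\tau h-o(h)$ whp. Since $|D|\le h$,
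$$\mathbb ED\ge\big((1-\eta)\sigma/4-\eta\tau-o(1)\big)h\ge1,$$
uniformly over standard ensembles.

Start from $M=0$ and overwrite by $\lfloor n^{0.6}\rfloor$ independent copies of $W$. The resulting $X$ is independent of $Y$, and
$$\mathbb EL(X,Y)\ge\varphi(q)n+n^{0.6}-O(\sqrt{n\log n}).$$
Under $(H_X)$, (9) would bound this by $\varphi(q)n+O(n^{0.4})$. ∎

Say that *$X$ is rigid* if, for some supporting line at $q$ and some $\beta>0$,
$$\mathbb E_Y\log\mathbb E_Xe^{\beta S(X_r,Y_m)}\le0\quad\text{for all }r,m.\tag{14}$$
Define rigidity of $Y$ symmetrically.

**Proposition 11.** $(H_X)$ implies that $X$ is rigid.

*Proof.* Fix $c_0$ with $\mu(0)^\ell\ge n^{-1/50}$. We first show that the planted block is improvable with probability $o(1)$, uniformly over ensembles.

Suppose this probability exceeds $p_0>0$ along a sequence. Cut all of $X$ into slots with a uniform offset. Replace the $\ell$ zeros in each improvable marked slot by its fresh letters, and truncate to length $n$. Call the result $W_0$, and put $Z_0=Y$.

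Let $\lambda=n\mu(0)^\ell/u$. The expected number $n_1$ of replacements is at least $p_0\lambda/2\ge n^{0.9}$. By (4), this coupling has
$$\sigma n\ge\delta\ell n_1/2,\qquad\tau n\le2\ell n_1.$$
Given $X$ and the fresh letters, which are independent of $Y$, the word $W_0$ is specified by one bit per marked slot. So $\iota n\le2\lambda$. Thus $\tau\le4\sigma/\delta$ and $\iota/\sigma\to0$. Lemma 9 with $\eta=\delta/32$, followed by Lemma 10, contradicts $(H_X)$.

Lemma 7 now gives $p(\theta,K)=1$ for some $\theta,K$. By Lemma 10 with $\eta=0$, every coupling has $\sigma\le\iota/\beta$, where $\beta=\theta/(20K)$.

Given $Y_{qn}$, tilt the law of $X_n$ by $e^{\beta L}$. The mean relative entropy of this tilt is at least the mutual information of the resulting coupling. Hence
$$\beta^{-1}\mathbb E_Y\log\mathbb E_Xe^{\beta L(X_n,Y_{qn})}\le(\varphi(q)+\sigma-\iota/\beta)n\le\varphi(q)n.$$
As a function of the two lengths, the left side is superadditive. Its scaling limit is concave and homogeneous, dominates $g$ by Jensen's inequality, and equals $g$ at $(1,q)$. A supporting line of this limit at $(1,q)$ gives (14). ∎

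## 7. Rigidity cannot hold for both words

Assume that $X$ is rigid, with line $(a,b)$. The set of $\beta$ satisfying (14) is an interval $(0,\beta_*]$. Taking $r=m=1$ and using $a+b<1$ shows that $\beta_*<\infty$. Write $\mu(x)$ for the product probability of a word $x$. For $\beta\le\beta_*$ define
$$V(y)=V_\beta(y)=\frac1\beta\log\sum_x\mu(x)e^{\beta S(x,y)},$$
where the sum is over words of all lengths. Changing one letter of $y$ changes $V$ by at most 1. Moreover,
$$V(yy')\le V(y)+V(y')\le V(yy')+C\log(2+|yy'|),\tag{15}$$
$$0\le\mathbb EV(Y_m)\le C\log(2+m),\tag{16}$$
$$\mathbb P\big(S(X_r,y)>V(y)+t\big)\le e^{-\beta t}.\tag{17}$$

To prove these, note first that splitting $x$ optimally shows that $V$ is subadditive. The function
$$V^*(y)=\max_r\beta^{-1}\log\mathbb Ee^{\beta S(X_r,y)}$$
is superadditive. Since $S\le|y|-ar$, lengths $r>C|y|$ contribute at most a constant times the term $r=0$. So $V^*\le V\le V^*+C\log(2+|y|)$, which gives (15).

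Jensen's inequality at $r=\lfloor m/q\rfloor$ gives $\mathbb EV(Y_m)\ge-o(m)$. Concentration and (14) give $\mathbb EV(Y_m)\le o(m)$. Subadditivity of $V$ and superadditivity of $V^*$ now give (16). Finally, (17) is Markov's inequality.

**Lemma 12.** For $\beta<\beta_*$,
$$\limsup_m\frac{\beta\,\mathbb EV_\beta(Y_m)}{\log m}\le3(1-\beta/\beta_*).$$

*Proof.* We concatenate tilted words, separated by markers from which the boundaries can nearly be recovered.

Fix $\beta'>\beta_*$ and lengths $r_0,m_0$ for which (14) fails at $\beta'$. Given $Y_{m_0}$, tilt $X_{r_0}$ by $e^{\beta'S}$. Let $s$ be the resulting mean of $S$, and $d$ the mean relative entropy. Then $d<\beta's$. Also $d>0$, since otherwise $s\le0$.

A *marker* $(w,v)$ is the concatenation of $k=\lceil3\log m/d\rceil$ independent copies of this pair. Write $Q(w\mid v)$ for its conditional law, and put
$$A(v)=\{w:Q(w\mid v)\ge m^2\mu(w)\}.$$
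Then $\mu(A(v))\le m^{-2}$. By the law of large numbers, $w\in A(v)$ with probability $1-o(1)$ as $m\to\infty$.

Independently, let $y$ be a copy of $Y_m$, and draw $x$ from
$$Q_y(x)=\mu(x)e^{\beta S(x,y)-\beta V(y)}.$$
The $Q_y$-probability of length $r$ is at most $e^{\beta(m-ar)}$, so $\mathbb E|x|\le Cm$. By Jensen's inequality and (16),
$$(\beta_*-\beta)\,\mathbb ES(x,y)\le\beta_*\mathbb EV_{\beta_*}(y)-\beta\,\mathbb EV_\beta(y)\le C\log m.$$
So $Q_y$ has mean relative entropy $O(\log m)$ with respect to an i.i.d. word of geometric length with mean $m$.

Count the occurrences of words from $A(v)$ that start in one residue class modulo $kr_0$. Under this reference law, the exponential of the count has mean at most $\mathbb Ee^{2|x|/m^2}=O(1)$. By the entropy inequality, its mean under $Q_y$, averaged over $y$, is $O(\log m)$. So $x$ contains $O(\log^2m)$ occurrences on average.

Concatenate $T$ independent copies:
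$$\mathbf X=x_1w_1\cdots x_Tw_T,\qquad\mathbf Y=y_1v_1\cdots y_Tv_T.$$
The word $\mathbf Y$ is i.i.d. Given $\mathbf X,\mathbf Y$ and the earlier boundaries, encode $|x_t|$ as follows. Record whether $w_t\in A(v_t)$. If so, record the rank of this occurrence among the occurrences of $A(v_t)$ from the start of $x_t$ onwards. Otherwise record $|x_t|$.

A nonnegative integer variable of mean $z$ has entropy at most $1+\log(1+z)$. The rank has mean $O(\log^2m)$. The second case has probability $o(1)$ and is independent of $x_t$. So the conditional entropy of all boundaries is at most $T\cdot o(\log m)$.

Writing $\mathsf H$ for entropy, the Gibbs variational inequality gives
$$\begin{aligned}\beta\,\mathbb EV(\mathbf Y)&\ge\mathbb E[\beta S(\mathbf X,\mathbf Y)+\log\mu(\mathbf X)]+\mathsf H(\mathbf X\mid\mathbf Y)\\&\ge T\big[\beta\,\mathbb EV(Y_m)+k(\beta s-d)-o(\log m)\big].\end{aligned}$$
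Let $T\to\infty$ and use (16). We obtain $\beta\,\mathbb EV(Y_m)\le kd(1-\beta/\beta')+o(\log m)$. Let $m\to\infty$ and then $\beta'\downarrow\beta_*$. ∎

**Lemma 13.** For some $\beta<\beta_*$, $\operatorname{Var}V_\beta(Y_m)\ge m^{0.99}$ for all large $m$.

*Proof.* Let $*$ be a letter of least $\mu$-probability, and let $\Gamma$ be its geometric waiting time. Put $z_\beta=\mathbb Ee^{\beta(1-b-a\Gamma)}$.

For every block of $k+1$ letters, the greedy rule of Lemma 2 has $\mathbb E_Xe^{\beta S}\ge z_\beta^{k+1}$. The improved rule does at least as well, and strictly better for some blocks. Applying it to successive blocks gives
$$\lim_m\frac{\beta_*\mathbb EV_{\beta_*}(Y_m)}m>\log z_{\beta_*}.$$
So $z_{\beta_*}<1$ by (16). By Jensen's inequality, $z_\beta$ is bounded away from 1 on $[\beta_*/2,\beta_*]$.

Grouping words $x$ by the value $s=L(x,*^\ell)$ gives
$$e^{\beta V(*^\ell)}\le\frac1{1-e^{-\beta a}}\sum_{s=0}^\ell z_\beta^se^{-\beta b(\ell-s)}.$$
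Thus $V(*^\ell)\le-c\ell$ for large $\ell$, uniformly in this range of $\beta$.

Take $\ell=\lfloor c'\log m\rfloor$ with $\nu(*)^\ell\ge m^{-0.005}$. By Lemma 12, we can choose $\beta$ so close to $\beta_*$ that $\max_{m'\le m}\mathbb EV(Y_{m'})\le c\ell/3$ for large $m$. By subadditivity, conditioning any given interval of $Y_m$ to equal $*^\ell$ makes the mean of $V(Y_m)$ at most $-c\ell/3\le-1$. The unconditional mean is nonnegative. So (1) gives variance at least $\lfloor m/\ell\rfloor m^{-0.005}$. ∎

**Proof of Theorem 2.** Suppose that $(H_X)$ and $(H_Y)$ both hold. By Proposition 11 and symmetry, both words are rigid. Take $V$ as in Lemma 13, with line $(a,b)$. Rigidity of $Y$ gives a line $(a',b')$ and a function $U$ on $X$-words satisfying the analogues of (15)–(17). Put $\kappa=b-b'$, so that $a'-a=q\kappa$.

Use the standard ensemble with $M=0$, and a cell of length $H\sim n^{0.1}$ as in Lemma 8. Except with probability $O(n^{-2})$, all factors $x$ of $X$ and $y$ of $Y$ satisfy
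$$S(x,y)\le V(y)+C\log n,\qquad|V(y)|\le C\sqrt{(|y|+\log n)\log n},\tag{18}$$
and likewise for $U$.

Cut the geodesic into cells, and sum the nonnegative *defects* $V(y)+C\log n-S(x,y)$. By (4), (15) and (16), the sum has mean $O((n/H)\log n)$. So a uniform cell has defect at most $\log^2n$ whp. By (15) and nonnegativity, every subpath within that cell then has defect $O(\log^2n)$. The same holds for $U$. Subtracting, whp every subpath of the geodesic in the cell, with factors $x,y$, satisfies
$$\big|V(y)+\kappa|y|-U(x)-q\kappa|x|\big|\le C\log^2n.\tag{19}$$
Let $(i_0,j_0)$ be the point where the geodesic enters the cell.

*Case 1: $\kappa\ne0$.* For a row $i$, call a column $j$ *compatible* if $X(i_0,i]$ and $Y(j_0,j]$ satisfy (19). By (15) and (18), two compatible columns differ by at most $\log^3n$. By (18) and (19), the geodesic advances at least $2\log^3n$ columns over any $\log^4n$ rows of the cell.

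Discard the marked slots whose word $R$ is not good, and those within $\log^4n$ rows of the previous marked slot. Whp only $o(\lambda)$ are discarded. Condition on $X$, the cell and the fresh letters, and fix a candidate value of $j_0$.

For the $r$-th remaining slot, let $\tau_r$ be the first column compatible with its first row, subject to $\tau_r\ge\tau_{r-1}+2\log^3n$ when $r>1$. These are stopping times for $Y$. For the true $j_0$, induction shows that the geodesic enters this slot in $[\tau_r,\tau_r+\log^3n]$.

Given the past at $\tau_r$, this interval contains an irregular column with probability at most $2e^{-c_1\ell}\log^3n=o(1)$. That event is determined by time $\tau_{r+1}$. Since $\lambda\ge n^{0.05}$, binomial domination and a union bound over $j_0$ show that whp only $o(\lambda)$ marked slots are entered at irregular columns. By Lemma 7(a) and (10), only $o(\lambda)$ marked slots are not improvable. This contradicts Lemma 8.

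*Case 2: $\kappa=0$.* Put $m=\lfloor H^{0.9}\rfloor$ and $A=m^{0.51}$. Condition on $X$ and the cell, and again fix a candidate $j_0$. Cut $Y$ after $j_0$ into blocks $y_1,y_2,\dots$ of length $m$. Set
$$f_i=U(X(i_0,i]),\qquad Z_s=\sum_{r\le s}\big(V(y_r)-\mathbb EV(Y_m)\big).$$
Then $(f_i)$ is fixed, while $Z$ is a centred random walk. Its steps have variance between $m^{0.99}$ and $m$, and sub-Gaussian tails on the scale $\sqrt m=o(A)$. By the invariance principle for triangular arrays, $Z/A$ converges to Brownian motion after rescaling time.

By Lemma 4(c), the cell's piece whp contains $\Theta(m^{1/9})$ blocks. For the true $j_0$, (15), (16), (18) and (19) show that whp all steps have size at most $m^{0.501}$ and
$$|f_i-Z_{\lfloor(j-j_0)/m\rfloor}|\le A/100\tag{20}$$
at every point $(i,j)$ of the geodesic in the cell.

In $m^{0.04}$ steps the walk has standard deviation at least $m^{0.515}\gg A\log^2n$. It therefore leaves $[-A\log^2n,A\log^2n]$ within $cm^{1/9}$ steps, except with probability $e^{-m^{c'}}$. We treat an upward exit; a downward exit is handled by changing signs.

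For an integer $0\le r<\lfloor\log^2n\rfloor$, consider $f$ between its first passages above $(r+0.2)A$ and $(r+0.8)A$. If either passage does not occur, (20) is impossible. Otherwise, because the correspondence in (20) is monotone, one of the following restrictions applies.

- If $f$ falls to $(r-2)A$ or below in this interval, then $Z$ must fall below $(r-1)A$ between its first passages to levels $rA$ and $(r+1)A$.
- If $f$ does not, then $Z$ cannot fall below $(r-3)A$ between its first passages above $(r+0.4)A$ and $(r+0.6)A$.

Which restriction applies depends only on $f$. Condition on the walk up to its first passage to level $rA$, with overshoot at most $m^{0.501}$. By Brownian convergence, it violates the applicable restriction with probability at least a fixed $c>0$. The outcome is known by its first passage to level $(r+1)A$.

So, with all steps at most $m^{0.501}$, all restrictions hold with probability at most $(1-c)^{\lfloor\log^2n\rfloor}$. A union bound over the $O(n)$ values of $j_0$ contradicts (20).

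Both cases are impossible. This proves Theorem 2, and with it Theorem 1. ∎

## 8. Proof of Theorem 3

Take $q=1$. Inequality (2) applies to every letter, since $\nu$ is uniform. In this section $o(1)$ means that first $n\to\infty$ and then $d\to\infty$.

Let $x$ be a tile, $x^*$ its original i.i.d. content, and $v$ its geodesic piece. Call the tile *bad* if some factor $v'$ starting in the first $d^2$ positions of $v$ satisfies one of the following:

- $|L(w,v')-g(|w|,|v'|)|>\delta\ell/2$ for some factor $w$ of $x^*$;
- $L(c^\ell,v')>\min(\ell,|v'|/|\mathcal A|)+\delta\ell/2$ for some letter $c$.

For an i.i.d. piece of any fixed length, this has probability at most $e^{-c\ell^2/d}$. Since $\ell^2/d\gg\log d$, Lemma 3 shows that the expected fraction of bad tiles is $o(1)$. The blocks change only a fraction $o(1)$ of each tile. So the proof of Lemma 4(b) gives $|v|/(2d)\in F'$ for all but an expected fraction $o(1)$ of the tiles.

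For every remaining tile that contains a block, (2) gives
$$L(x,v)\le g(2d,|v|)-\tfrac52\delta\ell,\qquad L(x^*,v)\ge g(2d,|v|)-\tfrac12\delta\ell.$$
Restoring such a tile increases $L(X,Y)$ by at least $2\delta\ell$. Restoring any other tile decreases it by at most $\ell$.

Let $E_i$ be the event that tile $i$ contains a block. For large $d$, the average over $i$ of $\mathbb E[L\mid E_i^c]-\mathbb E[L\mid E_i]$ is therefore at least $\delta\ell$. By (1), the variance is at least $cn\ell^2/d$. The Efron–Stein inequality, applied to the tiles and the letters of $Y$, gives the upper bound $O(n)$. ∎
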